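\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\T{\mathbb T}
\def\CP{\mathbb{C}P}
\def\A{\mathcal A}
\def\I{\mathcal I}
\def\NN{\mathcal N}
\def\RR{\mathcal R}
\def\CC{\mathcal C}
\def\VV{\mathcal V}
\def\Fi{\varphi}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}
\def\tot{\mathrm{tot}}

\begin{document}

\title[Degenerate elliptic extrema]{Degenerate elliptic extrema and the Hofer--Zehnder conjecture\\ for large minimal Chern number}
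\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a degenerate, slowly rotating extremum of a Hamiltonian diffeomorphism of a closed rational symplectic manifold forces infinitely many periodic points. This was known when all Floquet multipliers equal $1$; we only require that $1$ is a multiplier. We deduce the homological Hofer--Zehnder conjecture for all closed monotone $2n$-manifolds with minimal Chern number at least $n$. This holds over every field, with no assumption on quantum homology and no non-degeneracy assumption. The proof builds an approximate circle symmetry near the extremum. Each missing period then costs one power of the equivariant parameter in Floer homology, and the rotation supplies too few such powers.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview of the results}

\subsection{Motivation}
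We study Hamiltonian diffeomorphisms $\Fi=\Fi_H$ with only finitely many periodic points, on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. All maps are $C^\infty$, and we only consider periodic points with contractible orbits. Our conventions, and the results we quote, are in Appendix \ref{App}.

By Franks \cite{Fr}, such a map of $S^2$ has exactly two periodic points. Hofer--Zehnder \cite[p.263]{HZ} conjectured a similar minimality in all dimensions. In the form due to Shelukhin \cite{Sh}, the \textbf{homological Hofer--Zehnder conjecture} says that if $\Fi$ has finitely many periodic points, then
\begin{equation}\label{EqHZ}
\NN(\Fi;\F):=\sum_{x\in\mathrm{Fix}(\Fi)}\dim_\F HF^{\loc}_*(x;\F)\;=\;\dim_\F H_*(M;\F)
\end{equation}
for a field $\F$. It is known when the even quantum homology is semisimple, by Shelukhin for monotone $M$ and by Atallah--Lou \cite{AL} for semipositive $M$, and for toric $M$ by Bai--Xu \cite{BX}. Complementary results are due to Bai--Shelukhin--Wilkins--Xu \cite{BSWX}. It holds vacuously when $M$ satisfies the Conley conjecture, see \cite{GG15,GG19}.

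Without information on quantum homology, one would like to argue from the fixed points themselves, and one then has to understand the degenerate ones. The main tool for this is the theorem that a \textbf{symplectically degenerate maximum (SDM)} forces infinitely many periodic points. It goes back to Hingston \cite{Hi} and Ginzburg \cite{Gi}. It was extended to rational $M$ by Ginzburg--G\"urel \cite{GG09}, and to all closed $M$ in \cite{BSWX}. An SDM is \emph{totally} degenerate: all its multipliers, i.e.\;the eigenvalues of $d_x\Fi$, equal $1$. When $c_1$ is non-zero on spheres, however, the extrema produced by Floer theory can rotate in some directions and be degenerate in the others. We show that these also force infinitely many periodic points.

\subsection{Degenerate slow extrema force periodic orbits}

\begin{de}
A fixed point $x$ is \textbf{slow} if all its multipliers have argument in $(-2\pi\theta_0,2\pi\theta_0)$, where $\theta_0:=\tfrac{1}{100n}$. Then $d_x\Fi=e^L$ for the principal logarithm $L$, and the path $e^{tL}$ defines the \textbf{short grading} on local Floer homology. An isolated slow fixed point is a \textbf{slow maximum} if $HF^{\loc}_n(x)\neq0$ in the short grading, and a \textbf{slow minimum} if $HF^{\loc}_{-n}(x)\neq 0$.\footnote{By Lemma \ref{LemExtremum} this does not depend on the field, and all multipliers then lie on the unit circle.} It is \textbf{degenerate} if $1$ is a multiplier.
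\end{de}

Thus an SDM is a slow maximum whose only multiplier is $1$.

\begin{thm}\label{ThmForcing}
Suppose $\omega(\pi_2(M))\subset\lambda\Z$ for some $\lambda>0$. Let $x$ be a degenerate slow maximum of $\Fi_H$, with a capping $\bar x$. For any $\eps>0$ and any large enough integer $K$, all but at most $K/10$ of the integers $k\in(K,2K)$ admit a $k$-periodic orbit with action in
$$
k\A_H(\bar x)+(0,\eps)+\lambda\Z.
$$
In particular, a degenerate slow maximum or minimum forces infinitely many periodic points.
\end{thm}

No non-resonance, Diophantine or twist condition is imposed. Slowness can often be achieved by iterating. Recall from \cite[Sec.4]{GG10} that the germ of $\Fi$ at an isolated fixed point can be deformed, keeping that point uniformly isolated, into the product of a non-degenerate germ and a totally degenerate germ. We call the latter its \textbf{degenerate part}.

\begin{cor}\label{CorElliptic}
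Let $M$ be as above. Suppose the degenerate part of an isolated fixed point $x$ is an SDM of positive dimension. Suppose the other multipliers lie on the unit circle, and let $e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_m}$ be the Krein-positive ones. If $\sum a_l\theta_l\notin\Z$ for all integers $a_l\geq0$ which are not all zero, then $\Fi$ has infinitely many periodic points.
\end{cor}

\begin{ex}
For $m=1$ the condition just says that $\theta_1$ is irrational. For $m\geq 2$ it allows resonances such as $\theta_1=\theta_2$ or $\theta_1=2\theta_2$.
\end{ex}

\subsection{The Hofer--Zehnder conjecture holds for large minimal Chern number}
We call $M$ \textbf{monotone} if $[\omega]$ and $c_1(M)$ are non-zero and positively proportional on $\pi_2(M)$. We then write $\omega(\pi_2(M))=\lambda\Z$ and $c_1(\pi_2(M))=N\Z$, with $\lambda,N>0$.

\begin{thm}\label{ThmHZ}
Let $M$ be monotone with $N\geq n$, and suppose $\Fi$ has finitely many periodic points. Then:
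\begin{enumerate}
\item the Hofer--Zehnder equality \eqref{EqHZ} holds over every field;
\item $\Fi$ has an elliptic periodic point all of whose iterates are non-degenerate;
\item $\pi_1(M)$ has no proper subgroup of finite index.
\end{enumerate}
In particular, the Conley conjecture holds for such $M$ whenever $M$ has a non-trivial connected finite cover.
\end{thm}

\begin{ex}
Generic rotations of $\CP^n$ and of quadrics have finitely many periodic points, so the Theorem is not vacuous. The bound $N\geq n$ does not imply semisimplicity, as projective bundles over curves of positive genus show. These fall under (3).
\end{ex}

\begin{rmk}
We do not settle the Hofer--Zehnder conjecture for $N<n$, where the grading no longer produces a slow extremum. We also do not claim that the orbits in Theorem \ref{ThmForcing} stay near $x$.
\end{rmk}

\subsection{A circle action replaces total degeneracy}
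In Section \ref{SecNF} we approximate $\Fi$ near $x$ by the flow of an autonomous Hamiltonian $-G$. The function $G$ is invariant under a circle action which fixes precisely the degenerate directions. This is an averaging argument in the spirit of Moser \cite{Mo}. As $G$ may be flat in some directions, it is essential that the error is bounded by a power of $|dG|$, and not just by a power of the distance to $x$.

In Section \ref{SecModel} we extend $G$ to $\CP^n$ and study the equivariant Floer homology of its multiples. When the rotation at a fixed point completes a turn, the continuation map acquires an Euler class. This mechanism is familiar from Ritter \cite{Ri} and Ritter--\v{Z}ivanovi\'c \cite[Sec.7.5]{RZ}, and in equivariant form from Liebenschutz-Jones \cite{LJ}.

In Section \ref{SecVanishing} we show that a missing period $k$ of $\Fi$ forces the continuation map from $(k-1)G$ to $(k+1)G$ to vanish in all narrow action windows. We use Floer cylinders whose ends lie in $\CP^n$ and whose middle lies in $M$. Theorem \ref{ThmForcing} follows by counting.

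In Section \ref{SecHZ} we are left with a non-degenerate slow extremum. We combine Shelukhin's Smith inequality \cite{Sh} with the zero-energy pairs of pants of Seidel \cite{Se} and \c{C}ineli--Ginzburg--G\"urel \cite{CGG20} to show that its iterates represent non-nilpotent quantum homology classes.

\section{Example: a rotation coupled to a degenerate maximum}

This section is only an illustration. On $\C^2$ consider the Hamiltonian $-G$, where
$$
G(z,w)=\pi\theta|z|^2+(\pi|w|^2)^2,\qquad 0<\theta<\theta_0 .
$$
The origin is a degenerate slow maximum, with multipliers $e^{\pm2\pi i\theta},1,1$. The circle $\{z=0,\ \pi|w|^2=\frac1{2k}\}$ consists of $k$-periodic points of action $\frac{1}{4k}$. After adding time-dependent terms which couple $z$ and $w$, the plane $z=0$ need not persist, since it is not normally hyperbolic.

For an SDM, one traps the Hamiltonian between two explicit ones and uses a non-zero continuation map between their $k$-th iterates \cite{Gi}. Here those two would rotate $z$ at different speeds. For large $k$ the origin then has different indices for them, and the argument breaks down.

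Equivariantly for the rotation of $z$, the origin is not lost. Its class gets multiplied by one power of the equivariant parameter per turn, so by about $\theta k$ powers in $k$ iterations. We will see that each missing period uses up one such power, up to an error $o(k)$. As $\theta$ is small, few periods can be missing.

\section{A normal form with circle symmetry}\label{SecNF}

\subsection{Averaging up to a power of the gradient}

\begin{prop}\label{PropNF}
Let $x$ be a slow fixed point whose multipliers lie on the unit circle. There is a $1$-periodic family of Darboux charts $\iota_t:B\to M$ on a ball $B\subset\C^n$, with $\iota_t(0)=x(t)$, in which the flow is generated by $-(G+E_t)$, where:
\begin{enumerate}
\item $G(0)=0$, $dG(0)=0$, and $|E_t|+|dE_t|\leq C|dG|^{20}$;
\item $G$ is invariant under a diagonal unitary $S^1$-action on $\C^n=V_z\oplus V_w$ with fixed subspace $V_w$;
\item the linearised flow of $-G$ at $0$ is $e^{tL'}$, where $L'$ is conjugate to $L$, invertible on $V_z$ and nilpotent on $V_w$.
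\end{enumerate}
\end{prop}

\begin{proof}
We work with germs along the orbit. Start with periodic Darboux charts in which the linearised flow is $e^{tL}$. Write $H_t(\zeta)$ for the Hamiltonian in these charts, and $d\vartheta=\omega_0$.

\textbf{Step 1: unfolding.} Add a parameter $\kappa\in\R^{2n}$, and let $\ell_\kappa$ be the linear Hamiltonian generating translation by $\kappa$. On the space of $(t,\zeta,\kappa)$, with $t\in\R/\Z$, put
$$
Z=\partial_t+X_{H_t}+\kappa\cdot\partial_\zeta,\qquad \alpha=\vartheta-(H_t+\ell_\kappa)\,dt,\qquad \Pi=d\kappa_1\wedge\cdots\wedge d\kappa_{2n}.
$$
Then $Z(\kappa_i)=0$ and $\mathcal L_Z(\alpha\wedge\Pi)=d(\alpha(Z))\wedge\Pi$. Let $Q(t,\zeta,\kappa)\in\R^{2n}$ be the displacement of $\zeta$ under the time-one flow of $Z$. Along the orbit, $\partial_\kappa Q=\int_0^1e^{sL}ds$ is invertible. So $\Sigma=\{Q=0\}$ is a smooth invariant submanifold, filled by $1$-periodic orbits. Its ideal $\I$ is generated by the components of $Q$.

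Choose coordinates $(t,\sigma,v)$ with $\Sigma=\{v=0\}$ and $Z=\partial_t$ on $\Sigma$, the orbit being $\sigma=v=0$. The normal monodromy at $\sigma=0$ is conjugate to $e^L$. By Floquet theory with parameter $\sigma$, we may assume that the normal linearisation of $Z$ is $\dot v=\Lambda(\sigma)v$, with $\Lambda(0)$ conjugate to $L$. Let $S$ be the semisimple part of $\Lambda(0)$. After a $\sigma$-dependent linear change of $v$, the matrix $\Lambda(\sigma)$ preserves the eigenspaces of $S$, so it commutes with $S$. The closure $\T_0$ of $e^{\R S}$ is a torus acting on $v$. Let $\T=\R/\Z\times\T_0$, where the first factor translates $t$. In this proof, invariant means $\T$-invariant.

\textbf{Step 2: averaging along $\Sigma$.} Give $v,dv$ weight $1$, give $\partial_v$ weight $-1$, and give $t,\sigma$ weight $0$. Then $Z$ equals the invariant field $Z_0=\partial_t+\Lambda(\sigma)v\cdot\partial_v$ plus terms of positive weight. Put $j=2n+25$. Consider functions, forms, or vector fields without $\partial_t$-component, of a fixed weight at most $j$. We claim that $\mathcal L_{Z_0}$ is invertible on those with zero $\T$-average.

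Such tensors are functions of $(t,\sigma)$ with values in a finite-dimensional representation of $\T_0$, and $\mathcal L_{Z_0}=\partial_t+P(\sigma)$ for a matrix $P(\sigma)$ commuting with $\T_0$. On an isotypic summand $S$ acts by a scalar $i\nu$, where $|\nu|\leq2\pi(j+2)\theta_0<\pi$, and $\nu=0$ only for the trivial summand. The terms of $P$ involving $\partial_\sigma\Lambda$ are strictly triangular, so $i\nu$ is the only eigenvalue of $P(0)$ on that summand. Thus on the $m$-th Fourier mode in $t$, the matrix $2\pi im+P(\sigma)$ is invertible, uniformly in $m$ and small $\sigma$, unless $m=\nu=0$. This proves the claim.

Write $\equiv$ for equality modulo weight $>j$. Induction on the weight gives:
\begin{itemize}
\item[(a)] after a change of coordinates which preserves $t$ and fixes $\Sigma$, we have $Z\equiv$ an invariant field;
\item[(b)] every function is $\equiv Z(h)+{}$an invariant function, for some $h$;
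\item[(c)] if $\mathcal L_Z\Omega\equiv$ an invariant form, then $\Omega\equiv$ its own $\T$-average.
\end{itemize}
Apply (b) to $\alpha(Z)$, and replace $\alpha$ by $\alpha-dh$. By (c), $\kappa$ agrees with its average $\bar\kappa$ modulo $\I^{j+1}$. Also by (c), $\alpha\wedge\Pi$ agrees with its average modulo $\I^{j+1-2n}=\I^{26}$.

\textbf{Step 3: restricting to $\kappa=0$.} The map $(t,\zeta,\kappa)\mapsto(t,\zeta,\bar\kappa)$ is the identity modulo $\I^{j+1}$. Conjugating the action by it makes $\kappa$ and $\Pi$ exactly invariant. So $\T$ acts on the slice $\kappa=0$, and there $\alpha$ agrees with its average $\bar\alpha$ modulo $\I^{26}$. From now on we restrict everything, including $\I$, to this slice.

Choose new coordinates $(t,\zeta)$ in which $\R/\Z$ translates $t$ and $\T_0$ acts linearly on $\zeta$. Then $\bar\alpha=\bar\vartheta+G\,dt$, where $\bar\vartheta$ and $G$ are $\T_0$-invariant and independent of $t$. By the equivariant Darboux theorem we may assume that $d\bar\vartheta=\omega_0$, and that $\T_0$ is diagonal and unitary. Subtracting a multiple of $dt$, we assume $G(0)=0$.

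Let $\beta_t$ be the restriction of $\alpha-\bar\alpha$ to the $t$-slice. Moser's vector field $W_r$, defined by $i_{W_r}(\omega_0+r\,d\beta_t)=-\beta_t$, has coefficients in $\I^{26}$. Its time-one flow $\psi_t$ is $1$-periodic in $t$, is the identity modulo $\I^{26}$, and satisfies $\psi_t^*(\bar\vartheta+\beta_t)=\bar\vartheta+dg_t$ with $g\in\I^{26}$. Hence $(t,\zeta)\mapsto(t,\psi_t(\zeta))$ pulls $\alpha$ back to
$$
\bar\vartheta+(G+E_t)\,dt+dg,\qquad E\in\I^{25}.
$$
As $Z$ spans $\ker d\alpha$, this gives charts $\iota_t$ in which the Hamiltonian is $-(G+E_t)$.

\textbf{Step 4: the three properties.} We have $|E_t|+|dE_t|\leq C|Q|^{24}$. Along a trajectory, $|Q|$ changes by a bounded factor in unit time. So Gronwall's inequality bounds the displacement by $|Q|\leq C(|dG|+|Q|^{24})$. Thus $|Q|\leq C|dG|$ near the orbit, which proves (1).

In the coordinates of (a), the linearisation of $Z-\partial_t$ along the orbit is $0\oplus S$ plus a commuting nilpotent matrix. The conjugation in Step 3 and the maps $\psi_t$ have trivial derivative along the orbit. So the semisimple part of $L'$ generates the action of $\T_0$ on $\C^n$, and its eigenvalues are among $0$ and those of $L$. Hence $L'$ is the principal logarithm of the linearised return map, and its generalised kernel $V_w$ is the fixed subspace of $\T_0$. Any homomorphism $S^1\to\T_0$ with the same fixed subspace gives (2) and (3).
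\end{proof}

\subsection{Slow extrema are extrema of the normal form}

\begin{lm}\label{LemExtremum}
An isolated slow fixed point is a slow maximum if and only if its multipliers lie on the unit circle and $G$ has a strict local minimum at $0$.
\end{lm}
\begin{proof}
Let $x$ be a slow maximum. Small non-degenerate perturbations of $\Fi$ have fixed points near $x$ of short index $n$. That index is half the signature of the quadratic form generating the logarithm, up to sign. So these forms are definite, and in the limit $L$ has imaginary eigenvalues.

Now assume that the multipliers lie on the unit circle. Critical points of $G$ are fixed points of $\Fi$, so $0$ is an isolated critical point. For $r\in[0,1]$, the time-one map of $-(G+rE_t)$ displaces $\zeta$ by
$$
\textstyle\big(\int_0^1e^{sL'}ds\big)X_{-G}(\zeta)+o(|dG(\zeta)|).
$$
So $0$ is a uniformly isolated fixed point of this family. The same holds for the family $-rG$, for $r\in[r_0,1]$ with $r_0>0$. By (F1), $HF^{\loc}_*(x)$ in the short grading is the local Morse homology of $-G$ in degree $*+n$. This is non-zero in top degree precisely at a strict local maximum.
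\end{proof}

\section{Equivariant Floer homology of the model}\label{SecModel}

\subsection{The model on $\CP^n$}
Let $x$ be a degenerate slow maximum, so $V_w\neq0$. Give $\CP^n$ the Fubini--Study form for which lines have area $\lambda$. View $B$ as a small standard ball around a toric fixed point $o$, so the $S^1$-action extends to $\CP^n$. After shrinking $B$, extend $E_t$ smoothly, and extend $G$ to an $S^1$-invariant function which is positive away from $o$. Let $f\geq0$ be the toric Morse function which equals $\pi\sum_l l|\zeta_l|^2$ on $B$. Its critical values are $0,\lambda,\ldots,n\lambda$.

In this section and the next we work over $\Q$. For a function $F$ on $\CP^n$, abbreviate
$$
C^{(a,b)}(F):=CF^{(a,b)}(-F).
$$
So $F\leq F'$ gives a continuation map from $F$ to $F'$. All our windows have length less than $\lambda/2$, so no spheres bubble off. We use the standard complex structure, and we achieve transversality by small perturbations of the Hamiltonian \cite{FHS}. Only finitely many functions will occur, and their action spectra are closed and nowhere dense. We tacitly move the ends of windows off these spectra, and we choose the perturbations last.

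For invariant $F$ we use the Borel construction over $\CP^D$, as a family Floer complex \cite{Hu,SS,LJ}. Take a Morse--Smale function on $\CP^D$ with critical points $c_0,\ldots,c_D$ of indices $0,2,\ldots,2D$, for example a toric one. Take a connection on $S^{2D+1}\to\CP^D$ which is flat near the $c_j$. Choose small perturbations $F_v$ of $F$, for $v\in S^{2D+1}$, with $F_{gv}=F_v\circ g^{-1}$ for $g\in S^1$. We require them to equal one fixed perturbation along a flat section near each $c_j$. We count pairs consisting of a horizontal lift $v(s)$ of a gradient line and a Floer solution for $F_{v(s)}$. This gives a complex
$$
C_D^{(a,b)}(F)=\textstyle\bigoplus_{j=0}^D C^{(a,b)}(F)\,c_j,
$$
with homology $H_D^{(a,b)}(F)$, and continuation maps which compose up to homotopy. The differential and the continuation maps never raise $j$, and they raise the action by at most an arbitrarily small error. Their blocks from $c_j$ to $c_j$ are the ordinary differential and continuation maps.

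Let $F_0=\eta_0f-\tau\leq0$, where $\eta_0>0$ is tiny and $\tau=\eta_0\max f$. For $a<0<\tau<b$, the complex of $F_0$ is generated by the critical points of $f$ with constant cappings. Its differential vanishes by parity, and $o\,c_D$ is the only generator of top degree. For invariant $F\geq0$, the \textbf{class of the extremum}
$$
e(F)\in H_D^{(a,b)}(F)
$$
is the image of $o\,c_D$ under continuation. It is natural in $F$ and in the window. For small $\eta\geq\eta_0$ we have $e(\eta f)=\pm[o\,c_D]$, by degree and because $o$ represents the fundamental class.

\subsection{Continuation maps and Euler classes}
Let $F$ be invariant, with $F(o)=0$ and $F\geq\eta f$ for a small $\eta\geq\eta_0$. Suppose that $o$ is a non-degenerate $1$-periodic orbit of $F$. The Hessian of $F$ is positive definite and splits over $V_z\oplus V_w$. Let $D_z(F)$ and $D_w(F)$ be the sums of the integer parts of its rotation numbers\footnote{These are the positive numbers $\theta_l$ for which the quadratic part of $F$ is symplectically equivalent to $\pi\sum\theta_l|\zeta_l|^2$.} on the two summands. So $o$ has index $n+2D_z+2D_w$.

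\begin{lm}\label{LemEuler}
If $D_w(F)>0$, then $e(F)$ is represented by a cycle containing none of the $o\,c_j$. If $D_w(F)=0$ and $D_z(F)=D$, it is represented by a cycle in which $o\,c_0$ has non-zero coefficient.
\end{lm}
\begin{proof}
Use a monotone linear homotopy from $\eta f$ to $F$. It is invariant, so before perturbing, the equation for $u$ does not involve $v(s)$. A solution from $o$ to $o$ has zero energy by \eqref{EqEnergy}, so it is constant. The linearised operator at this solution is the Floer operator of a monotone homotopy of quadratic Hamiltonians. By the same identity it is injective. Its cokernel is therefore an $S^1$-representation $O_z\oplus O_w$, with summands of real dimensions $2D_z$ and $2D_w$. The action on $O_w$ is trivial, and $O_z$ has no non-zero invariant vectors.

Realise $O_z\oplus O_w$ as an invariant complement of the image, consisting of compactly supported sections. Perturb the equation near $o$ by the inhomogeneous term $\delta\,\mathfrak s(v(0))$, where $\mathfrak s:S^{2D+1}\to O_z\oplus O_w$ is equivariant and $\delta$ is small. Keep all other perturbations away from $o$. By compactness, the solutions from $o$ to $o$ are close to the constant one. By the implicit function theorem, they correspond to the gradient lines for which $v(0)$ is a zero of a $C^1$-small perturbation of $\mathfrak s$.

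If $D_w>0$, take $\mathfrak s$ to be a non-zero constant in $O_w$. Then there are no solutions. In the second case take $\mathfrak s$ generic. The points on gradient lines from $c_D$ to $c_0$ fill a connected dense open subset of $\CP^D$. So up to sign the count is the Euler number of $S^{2D+1}\times_{S^1}O_z$. This is the product of the weights of $O_z$, which is non-zero.
\end{proof}

\begin{cor}\label{CorDies}
For all small $\eps>0$, all large enough $K$ and all $D$, we have $e(KG)=0$ in $H_D^{(-\eps,2\eps)}(KG)$, provided $\tau<\eps$.
\end{cor}
\begin{proof}
Let $F_1=\sqrt2f$. Its $1$-periodic orbits are the toric fixed points, and they are non-degenerate. For small $\eps$, the only capped orbit with action in $[-3\eps,3\eps]$ is $o$. As $V_w\neq0$, we have $D_w(F_1)>0$. So $e(F_1)=0$ in the window $(-2\eps,\eps)$.

Since $G>0$ away from $o$, we have $F_1-\eps\leq KG$ for large $K$. In the window $(-\eps,2\eps)$, the class $e(KG)$ is the image of $o\,c_D$ under continuation from $F_0-\eps$. That map factors through $H_D^{(-\eps,2\eps)}(F_1-\eps)=H_D^{(-2\eps,\eps)}(F_1)$.
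\end{proof}

\begin{cor}\label{CorSurvives}
For each $K$ there is a $D\leq\frac{K}{50}+1$ such that $e(2KG)\neq0$ in $H_D^{(-\eps,a_0)}(2KG)$ for all small $a_0>0$, provided $\tau<a_0$.
\end{cor}
\begin{proof}
Let $F=2KG+\eta f$ with $\eta>0$ small. Then $o$ is non-degenerate. By Proposition \ref{PropNF}(3), $D_w(F)=0$ and $D:=D_z(F)\leq2Kn\theta_0+1$.

As $o$ is an isolated orbit of $F$, trajectories which end at $o$ and leave a small neighbourhood of it have energy bounded below, uniformly in the perturbation. So for small $a_0$, every trajectory in the window which ends at $o\,c_0$ starts at some $o\,c_j$. By parity, none of these contributes to the differential. Thus the coefficient of $o\,c_0$ vanishes on boundaries, and $e(F)\neq0$ by Lemma \ref{LemEuler}. Finally, $e(F)$ is the image of $e(2KG)$.
\end{proof}

\section{Missing periods force continuation maps to vanish}\label{SecVanishing}

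\begin{prop}\label{PropVanishing}
Let $K$ be large, let $k\in(K,2K)$ be an integer, and let $0<a'-a\leq K^{-3/4}$. Suppose $H$ has no $k$-periodic orbit with action in $k\A_H(\bar x)+[a,a']+\lambda\Z$. Then the continuation map
$$
C^{(a,a')}((k-1)G)\to C^{(a,a')}((k+1)G)
$$
vanishes on homology.
\end{prop}

\subsection{Hybrid Floer cylinders}
Below, $C$ denotes constants independent of $K,k,a,a'$ and of the parameters $r,R$. Put $\rho=\sqrt G$. Since $G\geq0$ is smooth, $|dG|\leq C\rho$, so $\rho$ is Lipschitz. Let
$$
U=\{\rho<K^{-1/9}\}.
$$
For large $K$ this is a small neighbourhood of $o$ in $B$, and Proposition \ref{PropNF}(1) gives
\begin{equation}\label{EqSmallError}
|E_t|\leq \tfrac{1}{2k}G\quad\textrm{ and }\quad|dE_t|\leq CK^{-2}\qquad\textrm{on }U.
\end{equation}
On $M$, fix $1$-periodic compatible almost complex structures which agree via $\iota_t$ with that of $\CP^n$ on a fixed neighbourhood of $o$.

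We rescale the cylinder to $\R\times\R/k\Z$. For $R\geq0$ choose a smooth, odd, non-decreasing function $b(s)$ with
$$
b=0\ \textrm{ for }|s|\leq R+2,\qquad b=1\ \textrm{ for }s\geq R+\sqrt K,\qquad b'\leq 2/\sqrt K .
$$
Changing $R$ just translates its two halves. The two \textbf{slabs} are the regions $R\leq\pm s\leq R+\sqrt K$. For $r\in[0,1]$, put
$$
F_{s,t}=\big(1+\tfrac{b(s)}{k}\big)G+r\,(1-|b(s)|)\,E_t .
$$
Where $|s|\geq R+\sqrt K+2$ we add an arbitrarily small generic perturbation. At the two ends it equals the perturbations which define the two complexes.

The parameters $(r,R)$ move from $(0,0)$ to $(1,0)$, and then along $r=1$ with $R\to\infty$. For $R=0$, a \textbf{hybrid cylinder} is a Floer solution $u$ for $-F$ in $\CP^n$ which maps both slabs into $U$. For $r=1$, it consists of:
\begin{itemize}
\item a Floer solution $u$ for $-F$ in $\CP^n$, defined on $|s|\geq R$, which maps both slabs into $U$;
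\item a Floer solution for $H$ in $M$, defined on $|s|\leq R+2$, which equals $\iota_t(u)$ where $|s|\geq R$.
\end{itemize}
On the overlap the two equations correspond under $\iota_t$, and at $(1,0)$ the two definitions agree. We denote the whole object by $u$.

For loops in $B$, the action in $M$ is $k\A_H(\bar x)$ plus the action for $-(G+E_t)$. So if $u$ has asymptotics $y_\pm$, its \textbf{topological energy}
$$
\mathcal E(u)=\textstyle\int|\partial_su|^2+\int(\partial_sF)(u)
$$
is congruent to $\A(y_-)-\A(y_+)$ modulo $\lambda$. We take $y_\pm$ to be generators in the window $(a,a')$, and we only consider those $u$ with $\mathcal E(u)=\A(y_-)-\A(y_+)$. By \eqref{EqSmallError}, $\partial_sF\geq\frac{b'}{2k}G$ along $u$, apart from the small perturbation. Hence
\begin{equation}\label{EqBudget}
\int|\partial_su|^2+\int\frac{b'(s)}{2k}\,G(u)\;\leq\;2K^{-3/4}.
\end{equation}

\subsection{The slabs stay away from the boundary of $U$}

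\begin{lm}\label{LemConfine}
On both slabs, $\rho(u)\leq CK^{-1/8}$. For $r=0$ this holds without assuming that the slabs are mapped into $U$.
\end{lm}
\begin{proof}
A unit disc centred in a slab lies either in $|s|\geq R$ or in $|s|\leq R+2$. On it, $u$ solves a Floer equation in one closed manifold, with data bounded in $C^\infty$ independently of $K$. Its energy is small, so the usual rescaling argument gives uniform interior bounds on the derivatives of $u$ (see \cite{Sa}).

Differentiating in $s$, we see that $\partial_su$ solves a linear Cauchy--Riemann equation with bounded coefficients. Its inhomogeneous term is $\partial_sX_F$. On our disc this is supported in the slab, where it is at most $CK^{-3/2}$ by \eqref{EqSmallError}. The interior elliptic estimate gives
$$
|\partial_su|(s,t)\leq C\big(\|\partial_su\|_{L^2(\textrm{unit disc at }(s,t))}+K^{-3/2}\big).
$$
Integrate in $s$ across the slab, which has length $\sqrt K$, and use Cauchy--Schwarz and \eqref{EqBudget}. For every $t$ we get
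\begin{equation}\label{EqHorizontal}
\textstyle\int|\partial_su|\,ds\leq C(K^{1/4}K^{-3/8}+K^{-1})\leq CK^{-1/8}.
\end{equation}
By \eqref{EqBudget}, the slab contains a circle $s=s_0$ with $\int|\partial_su|^2dt\leq2K^{-5/4}$. On it, $\int|\partial_su|\,dt\leq CK^{-1/8}$. Since $dG(X_G)=0$, the Floer equation gives
$$
|\partial_t\rho(u)|\leq C(|\partial_su|+r|dE_t(u)|).
$$
So $\rho(u)$ oscillates by at most $CK^{-1/8}$ on that circle. By \eqref{EqHorizontal}, the same holds on the whole slab. Finally, $\frac{b'}{k}\,ds\,dt$ is a probability measure on the slab. So \eqref{EqBudget} provides a point of the slab where $G(u)\leq4K^{-3/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropVanishing}]
Take $K$ so large that $CK^{-1/8}<\frac12K^{-1/9}$. The condition on the slabs is open. So hybrid cylinders have the usual Fredholm theory, for a Cauchy--Riemann operator on the bundle glued from $u^*T\CP^n$ and $u^*TM$. They also have the usual coherent orientations \cite{FH}, which only depend on this operator and its asymptotics. Transversality comes from the perturbation on the outer parts.

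By Lemma \ref{LemConfine} the condition on the slabs also survives limits. No spheres bubble off in either manifold, as they would have area at least $\lambda$. So for bounded $R$, the parametrised moduli spaces are compact up to the breaking of Floer trajectories in $\CP^n$ at the two ends. We have $\mathcal E\geq0$ up to an arbitrarily small error, so such breaking occurs at generators in the window.

For large $R$ there are no hybrid cylinders. Otherwise, as $R\to\infty$, suitable circles in the middle parts would converge to a $k$-periodic orbit of $H$. This orbit is contractible. Modulo $\lambda$ and a small error, its action minus $k\A_H(\bar x)$ lies between $\A(y_+)$ and $\A(y_-)$. The action spectrum is closed, so this contradicts the hypothesis.

At $(r,R)=(0,0)$ the condition on the slabs is automatic by Lemma \ref{LemConfine}, so there we count the continuation map. The isolated points of the parametrised moduli spaces therefore define a chain homotopy from that map to zero.
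\end{proof}

\subsection{Counting the missing periods}

\begin{proof}[Proof of Theorem \ref{ThmForcing}]
We may assume that $\eps$ is small, and prove the claim with $3\eps$ in place of $\eps$. Call $k\in(K,2K)$ \textbf{missing} if there is no $k$-periodic orbit with action in $k\A_H(\bar x)+(0,3\eps)+\lambda\Z$. Suppose that $K$ is large and that more than $K/10$ periods are missing. More than $K/20$ of them have the same parity, and for these the intervals $(k-1,k+1)$ are disjoint.

Choose $D$ and $\tau<a_0<\eps$ by Corollary \ref{CorSurvives}. By Corollary \ref{CorDies} and the long exact sequence of windows,
$$
e(KG)=\partial\xi\ \textrm{ in }H_D^{(-\eps,a_0)}(KG),\qquad\textrm{for some }\xi\in H_D^{(a_0,2\eps)}(KG).
$$
Choose $a_0<a_1<\cdots<a_P=2\eps$ with gaps at most $K^{-3/4}$ and $P\leq CK^{3/4}$. For each integer $s\in[K,2K]$, filter $C_D^{(a_0,2\eps)}(sG)$ by giving $y\,c_j$ the \textbf{level} $i+j$ when $y$ has action in $(a_{i-1},a_i)$. The differential and the continuation maps raise neither $i$ nor $j$. So the associated graded complex is the direct sum of the ordinary complexes $C^{(a_{i-1},a_i)}(sG)\,c_j$, and the induced maps are ordinary continuation maps.

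Let $k$ be missing. By Proposition \ref{PropVanishing}, the map from $(k-1)G$ to $(k+1)G$ vanishes on the homology of each graded piece. So it sends a class represented at level at most $\ell$ to a class represented at level at most $\ell-1$. All levels lie between $1$ and
$$
P+D\leq CK^{3/4}+\tfrac{K}{50}+1<\tfrac{K}{20}.
$$
Hence $\xi$ maps to zero in $H_D^{(a_0,2\eps)}(2KG)$. So $e(2KG)=0$ in $H_D^{(-\eps,a_0)}(2KG)$, contradicting Corollary \ref{CorSurvives}.

Now suppose there are only finitely many periodic points. Then there are numbers $b_1,\ldots,b_d$ such that every $k$-periodic orbit has action congruent to some $k\A_H(\bar x)+kb_i$ modulo $\lambda$. Consider the set of $k$ with $kb_i\in(0,\eps)+\lambda\Z$. It has density $\eps/\lambda$ if $b_i/\lambda$ is irrational, and otherwise it is empty for small $\eps$. For small $\eps$ this contradicts the first claim. A slow minimum of $\Fi$ is a slow maximum of $\Fi^{-1}$.
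\end{proof}

\begin{proof}[Proof of Corollary \ref{CorElliptic}]
No $\theta_l$ is rational, so all iterations are admissible in the sense of (F2). By \cite[Thm.1.1 and Sec.4]{GG10}, the local Floer homology of $x^k$ is the tensor product of those of the $k$-th iterates of the two parts, and the degenerate part remains an SDM. By Gordan's theorem of the alternative, the hypothesis says that the Lie algebra of the closure of $\Z\cdot(\theta_1,\ldots,\theta_m)$ in $(\R/\Z)^m$ contains a vector with positive coordinates. So we can make all $k\theta_l$ small modulo $1$, with a prescribed common sign. For one of the two signs, the non-degenerate part has short index $m$. Then $x$ is a degenerate slow maximum of $\Fi^k$.
\end{proof}

\section{The Hofer--Zehnder conjecture for $N\geq n$}\label{SecHZ}

In this section $M$ is monotone with $N\geq n$, and $\Fi$ has finitely many periodic points. We work over $\F=\F_p$ for a prime $p$. Write $\beta_{\min}$, $\beta_{\max}$ and $\beta_\tot$ for the shortest, the longest and the total length of the finite bars. If there are none, these are $\infty$, $0$ and $0$.

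\subsection{Growth of the shortest bar}
For non-degenerate maps and $p=2$, an inequality of the following kind appears in \cite{CGG22}. We deduce the general case from (F4) by taking products.

\begin{lm}\label{LemShortest}
If $\psi^p$ has finitely many fixed points and $\NN(\psi^p)=\NN(\psi)$, then $\beta_{\min}(\psi^p)\geq p\,\beta_{\min}(\psi)$.
\end{lm}
\begin{proof}
Let $b=\dim H_*(M)$. We may assume $\NN(\psi)>b$. Put $\nu(s)=b+2\#\{\textrm{finite bars of length}>s\}$. By (F3), this function is multiplicative under products. So the $r$-fold product $\psi^{\times r}$ on the monotone manifold $M^r$ satisfies
$$
2\beta_\tot(\psi^{\times r})=\int_0^\infty(\nu(s)^r-b^r)\,ds .
$$
We have $\nu(s)=\NN(\psi)$ for $s<\beta_{\min}(\psi)$, and $\nu(s)<\NN(\psi)$ afterwards. Thus $2\beta_\tot(\psi^{\times r})/\NN(\psi)^r\to\beta_{\min}(\psi)$ as $r\to\infty$. The same holds for $\psi^p$. Now apply (F4) to $\psi^{\times r}$.
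\end{proof}

\subsection{The grading produces a slow extremum}\label{SubsecExtremum}
Replace $\Fi$ by an iterate so that all periodic points are fixed. For each fixed point $y$, list the following elements of $\R/\Z$: the arguments of its multipliers divided by $2\pi$, and the numbers $\Delta(\bar y)/2N$ and $\A_H(\bar y)/\lambda$. Together they form an element $g$ of a torus, and $\Fi^k$ gives the element $kg$. Let $\Gamma$ be the closure of $\Z g$.

After iterating again, $\Gamma$ is connected. Then no multiplier is a root of unity other than $1$, so $\NN(\Fi^k)$ does not depend on $k$, by (F2). After iterating once more, $g=\exp\xi$ for a very small $\xi\in\mathrm{Lie}\,\Gamma$. In particular, all fixed points are slow.

\begin{lm}\label{LemExists}
$\Fi$ has a non-degenerate slow extremum $x$.
\end{lm}
\begin{proof}
As $HF_n(H)\neq0$, some capped orbit $\bar x$ has $HF_n^{\loc}(\bar x)\neq0$. By (F1), $\Delta(\bar x)\in[0,2n]$. This number is very close to $2N\Z$, and $N\geq n$, so it is close to $0$ or to $2n$. The path $e^{tL}$ has mean index close to $0$. So in the short grading our class has degree $n$ or $-n$. By Theorem \ref{ThmForcing}, $x$ is non-degenerate.
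\end{proof}

Thus $d_x\Fi$ is conjugate to a unitary matrix with small irrational rotation numbers, all of the same sign. This proves Theorem \ref{ThmHZ}(2). The rotation numbers are the values on $\xi$ of the differentials of $n$ characters of $\Gamma$. So there is a non-empty open convex cone $\CC\subset\mathrm{Lie}\,\Gamma$ with the following property. If $kg=\exp\eta$ with $\eta$ small, then $x$ is a slow maximum of $\Fi^k$ when $\eta\in\CC$, and a slow minimum when $\eta\in-\CC$.

Fix a capping $\bar x$. Suppose $kg=\exp\eta$ and $k'g=\exp\eta'$, with $\eta,\eta'$ small. The mean indices of $\bar x^k$ and $\bar x^{k'}$ add up to that of $\bar x^{k+k'}$, and the same holds for the corresponding short paths. Hence
\begin{equation}\label{EqIndexAdd}
\mu(\bar x^k)+\mu(\bar x^{k'})-\mu(\bar x^{k+k'})=n\qquad\textrm{if }\eta'\in\CC\textrm{ and }\eta,\ \eta+\eta'\textrm{ lie in the same cone }\pm\CC .
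\end{equation}

\subsection{Iterates of the extremum survive in quantum homology}
Let $c_k=k\A_H(\bar x)$. For small $\delta>0$, let $\pi_k$ be the coefficient of $\bar x^k$, viewed as a functional on $HF^{(a,c_k+\delta)}(H^k)$ for any $a<c_k$.

\begin{prop}\label{PropSurvive}
There are an integer $l$ and a ball $\VV$ around $0$ in $\mathrm{Lie}\,\Gamma$ such that the following holds whenever $k=p^lm$ and $mg=\exp\eta$ with $\eta\in\VV\cap\pm\CC$.
\begin{enumerate}
\item $\pi_k$ vanishes on the kernel of $HF^{<c_k+\delta}(H^k)\to HF(H^k)$.
\item The class $\bar x^k\in HF^{(c_k-\delta,c_k+\delta)}(H^k)$ lifts to $HF^{<c_k+\delta}(H^k)$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: iterates with only long bars.} The augmented action $\widehat\A(y)=\A_H(\bar y)-\frac{\lambda}{2N}\Delta(\bar y)$ does not depend on the capping. By (F1) and (F3), the two ends of a finite bar come from orbits whose mean indices differ by at most $2n+1$. So each finite bar of $\Fi^j$ has length within $C_0=\frac{(2n+1)\lambda}{2N}$ of a number $j(\widehat\A(y)-\widehat\A(y'))$. Thus there is a $c>0$ such that
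\begin{equation}\label{EqDichotomy}
\beta_{\min}(\Fi^j)>C_0\quad\Longrightarrow\quad\beta_{\min}(\Fi^j)\geq cj-C_0 .
\end{equation}
Modulo $\lambda$, the differences of actions of $\Fi^j$ are $\lambda$ times the values on $jg$ of finitely many characters of $\Gamma$. Points of $p$-power order are dense in $\Gamma$. Choose such a point $h$ at which none of the non-trivial characters among these vanishes. Then $\beta_{\min}(\Fi^j)\geq c'$ for some $c'>0$, whenever $jg$ is near $h$. Choose $l$ with $p^lh=0$ and $p^lc'>C_0$. By Lemma \ref{LemShortest} and \eqref{EqDichotomy},
\begin{equation}\label{EqLong}
\beta_{\min}(\Fi^{p^lj})\geq c\,p^lj-C_0\qquad\textrm{whenever }jg\in h+\exp(2\VV),
\end{equation}
for a small ball $\VV$. We take $\VV$ so small that $p^l\VV$ is still small.

\textbf{Step 2: proof of (1).} Suppose $\alpha\in HF^{<c_k+\delta}(H^k)$ vanishes in $HF^{<c_k+B}(H^k)$, where $B\geq 1$. There are arbitrarily large $m'$ with $m'g=h+\exp\eta'$, where $\eta'\in\VV\cap\CC$ and $\eta+\eta'$ lies in the same cone as $\eta$. Put $k'=p^lm'$ and $c_*=c_{k+k'}$. Then $k'g=\exp(p^l\eta')$, so \eqref{EqIndexAdd} holds. By \eqref{EqLong}, for large $m'$ neither $\Fi^{k'}$ nor $\Fi^{k+k'}$ has a finite bar of length at most $3B$. We now shrink $\delta$, which does not change the group containing $\alpha$. We also increase $B$ slightly to avoid the action spectra.

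The absence of short bars for $\Fi^{k'}$ gives a class $\alpha'\in HF^{(c_{k'}-2B,\,c_{k'}+\delta)}(H^{k'})$ with $\pi_{k'}(\alpha')=1$. Consider the product $\alpha*\alpha'$ and its images under
$$
HF^{(c_*+\delta-2B,\,c_*+2\delta)}(H^{k+k'})\to HF^{(c_*-B,\,c_*+2\delta)}(H^{k+k'})\to HF^{(c_*-B,\,c_*+B+\delta)}(H^{k+k'}).
$$
Its image in the last group is zero, because $\alpha$ vanishes at level $c_k+B$. The second map is injective, as $\Fi^{k+k'}$ has no short bars. So $\pi_{k+k'}(\alpha*\alpha')=0$. By (F6), $\pi_k(\alpha)=0$.

\textbf{Step 3: proof of (2).} Part (1) also holds for $\Fi^{-1}$, with the two cones exchanged. By the duality in (F5), it says that the image of $\bar x^k$ in $HF^{(c_k-\delta,\infty)}(H^k)$ comes from $HF(H^k)$. So the connecting map to $HF^{<c_k-\delta}(H^k)$ kills $\bar x^k$.
\end{proof}

\subsection{The longest bar grows sublinearly}
Let $\RR=QH_{2n}(M)$. This is a commutative $\F$-algebra with unit $[M]$. It is spanned by $[M]$ if $N>n$, and by $[M]$ and $q^{-1}[\mathrm{pt}]$ if $N=n$. So its elements have action level at most $\lambda$. For an idempotent $e\in\RR$ and a Hamiltonian $F$, put $\gamma_e(F)=c(e,F)+c(e,\bar F)$, where $\bar F$ generates the inverse flow. If $[M]=\sum e_i$ for non-zero idempotents $e_i$, then
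\begin{equation}\label{EqDepth}
\beta_{\max}(\Fi_F)\leq\textstyle\max_i\gamma_{e_i}(F).
\end{equation}
This is the argument of \cite{KS,Sh}, which we recall. Let $\alpha\in HF^{<a}(F)$ vanish in $HF(F)$. Multiply it by a class for $\bar F$ representing $e_i$. The product lies in filtered quantum homology, which has no finite bars, so it is zero. Multiplying by a class for $F$ representing $e_i$ shows that $e_i*\alpha$ vanishes at any level above $a+\gamma_{e_i}(F)$. Now sum over $i$.

\begin{prop}\label{PropSublinear}
$\beta_{\max}(\Fi^k)=o(k)$.
\end{prop}
\begin{proof}
Suppose first that $\RR$ is not local. Then $N=n$ and $\RR=\F e_1\oplus\F e_2$ for idempotents $e_i$. We argue as in \cite{EP}. Let $b\in QH_0(M)=q\RR$ pair non-trivially with $e_i$. Then $b*e_i$ is a non-zero multiple of $qe_i$, so $c(e_i,F)-\lambda\leq c(b,F)+\lambda$. By \eqref{EqDuality}, $\gamma_{e_i}(F)\leq2\lambda$. So $\beta_{\max}$ is bounded, by \eqref{EqDepth}.

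Now suppose that $\RR$ is local. There are infinitely many $k=p^lm$ with $mg=\exp\eta$ and $2\eta\in\VV\cap\CC$. For such $k$, let $\alpha$ be a lift of $\bar x^k$ as in Proposition \ref{PropSurvive}(2). By \eqref{EqIndexAdd} and (F6), $\pi_{2k}(\alpha*\alpha)=\pm1$. By Proposition \ref{PropSurvive}(1) for $2k$, the image of $\alpha$ in quantum homology has non-zero square.

The mean index of $\bar x^k$ is close to $2N\Z$, so we can recap $\alpha$ to make it close to $0$. Then $\alpha$ has Floer degree $n$, and action at most $k\widehat\A(x)+\lambda$. It represents an element of $\RR$ with non-zero square. As $\RR$ is local of dimension at most two, this element is invertible. Hence
$$
c([M],H^k)\leq k\widehat\A(x)+2\lambda
$$
for infinitely many $k$. By subadditivity, $\lim\frac1kc([M],H^k)$ exists, so it is at most $\widehat\A(x)$. For $\Fi^{-1}$ the same argument, using the same point $x$, gives the bound $-\widehat\A(x)$. Thus $\gamma_{[M]}(H^k)=o(k)$, and we conclude by \eqref{EqDepth}.
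\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHZ}]
Part (2) was proved in Section \ref{SubsecExtremum}.

For (1), return to the original $\Fi$. Bar lengths are Lipschitz for the Hofer metric, so Proposition \ref{PropSublinear} for an iterate of $\Fi$ implies it for $\Fi$. By (F2) and (F3), the number of finite bars of $\Fi^k$ is bounded. So (F4) gives
$$
p^j\beta_\tot(\Fi)\leq\beta_\tot(\Fi^{p^j})=o(p^j).
$$
Thus $\Fi$ has no finite bars, which is \eqref{EqHZ} over $\F_p$. Over $\Q$, (F3) and universal coefficients give
$$
\dim H_*(M;\Q)\leq\NN(\Fi;\Q)\leq\NN(\Fi;\F_p)=\dim H_*(M;\F_p),
$$
and the two ends agree for large $p$. Other fields follow by extension of scalars.

For (3), a proper subgroup of finite index gives a connected regular finite cover $\widetilde M$ with a deck transformation $\sigma\neq\mathrm{id}$. It is monotone with the same $N$, and the lifted Hamiltonian has finitely many contractible periodic orbits. Apply Proposition \ref{PropSurvive} on $\widetilde M$, with $k$ and $\alpha$ chosen as in the local case above, so $\alpha$ has Floer degree $n$ after recapping. The class $\sigma_*\alpha$ lifts the orbit of $\sigma(x)\neq x$, so $\pi_k(\alpha-\sigma_*\alpha)=1$. However, $\sigma$ acts trivially on $QH_{2n}(\widetilde M)$, since it fixes the fundamental class and the point class. So $\alpha-\sigma_*\alpha$ vanishes in total Floer homology. This contradicts Proposition \ref{PropSurvive}(1).
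\end{proof}

\appendix
\section{Conventions for Hamiltonian Floer theory}\label{App}

We follow \cite{GG10,GG19,Sh}. Thus $i_{X_H}\omega=-dH$, and a capped loop has action $\A_H(\bar x)=\int H_t(x)\,dt-\int_{\bar x}\omega$. A solution of $\partial_su+J(\partial_tu-X_{H_s})=0$ from $\bar x_-$ to $\bar x_+$ satisfies
\begin{equation}\label{EqEnergy}
\textstyle\int|\partial_su|^2-\int(\partial_sH_s)(u)=\A_{H_-}(\bar x_-)-\A_{H_+}(\bar x_+).
\end{equation}
The Conley--Zehnder index $\mu$ equals $n$ at a non-degenerate maximum with small Hessian. We write $\Delta$ for the mean index, and $H^k$ for the $k$-th iterate of $H$. For monotone $M$, the Novikov variable $q$ lowers the action by $\lambda$ and the degree by $2N$, and $HF_*(H)\cong QH_{*+n}(M)$. We use the following known results. In (F3)--(F6), $M$ is any closed monotone manifold.

\begin{enumerate}
\item[(F1)] \cite[Sec.3]{GG10}. The local Floer homology of an isolated capped orbit lies in degrees $[\Delta-n,\Delta+n]$. It is constant in families for which the orbit is uniformly isolated. For a $C^2$-small autonomous Hamiltonian it is local Morse homology, shifted down by $n$. If all orbits are isolated, the Floer homology of a narrow window around $c$ is the sum of the local groups of action $c$.

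\item[(F2)] \cite[Sec.1.1]{GG10}. Call $k$ \textbf{admissible} if no multiplier other than $1$ is a $k$-th root of unity. Admissible iterates of an isolated fixed point are isolated, with the same local Floer homology up to a shift. So if all iterates are isolated, $\dim HF^{\loc}_*(x^k)$ is bounded.\footnote{In \cite{GG10} the coefficients are $\Z/2$. The proofs apply over any field, and the results are used in that form in \cite{Sh}.}

\item[(F3)] \cite{UZ,Sh}. Suppose $\psi$ has finitely many fixed points. Up to recapping, its barcode has $\dim H_*(M)$ infinite bars and $\frac12(\NN(\psi)-\dim H_*(M))$ finite bars. The ends of a finite bar are the actions of capped orbits with local homology in consecutive degrees. Bar lengths are Lipschitz for the Hofer metric. Over the Novikov ring $\Lambda_0$, Floer homology has a free summand for each infinite bar, and a summand $\Lambda_0/T^\beta\Lambda_0$ for each bar of length $\beta$. So by the K\"unneth formula, finite bars of lengths $\beta,\beta'$ in two factors give two bars of length $\min(\beta,\beta')$ in the product, and an infinite bar in one factor reproduces the bars of the other.

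\item[(F4)] \cite[Thm.D]{Sh}. If $\psi^p$ has finitely many fixed points, then $p\,\beta_\tot(\psi;\F_p)\leq\beta_\tot(\psi^p;\F_p)$.

\item[(F5)] \cite{EP,GG19,Sh}. The pair-of-pants product has degree $-n$ and induces the quantum product. It adds action filtrations, so it maps $HF^{<a}\otimes HF^{(a',b')}$ to $HF^{(a+a',a+b')}$, and the spectral invariants $c(\cdot,F)$ are subadditive. The group $HF_*^{(a,b)}(F)$ is naturally dual to $HF_{-*}^{(-b,-a)}(\bar F)$. For $0\neq e\in QH_{2n}(M)$ this gives
\begin{equation}\label{EqDuality}
c(e,\bar F)=-\inf\{c(b,F):b\in QH_0(M),\ \textrm{the coefficient of }[\mathrm{pt}]\textrm{ in }b*e\textrm{ is non-zero}\}.
\end{equation}

\item[(F6)] \cite[Sec.3]{CGG20}, after \cite{Se}. Let all iterates of $x$ be non-degenerate, and suppose $\mu(\bar x^k)+\mu(\bar x^{k'})-\mu(\bar x^{k+k'})=n$. Model the pair of pants as a branched cover of the cylinder. Then the zero-energy solution which covers the trivial cylinder over $x$ is regular. Consequently, for small $\delta$ and classes of action below $c_k+\delta$ and $c_{k'}+\delta$,
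$$
\pi_{k+k'}(\alpha*\alpha')=\pm\,\pi_k(\alpha)\,\pi_{k'}(\alpha').
$$
Indeed, perturb $H$ only away from $x$. A solution contributing to the left side has energy at most $2\delta$, up to the perturbation. By compactness it is close to the zero-energy solution, which counts once.
\end{enumerate}

\end{document}
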